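\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\title[Contour Lines]{Contour Lines of the Brownian Sheet\\ and of Dynamical Random Walks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{pbm}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\renewcommand{\d}{\delta}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Sn}{\mathscr{S}_n}
\newcommand{\U}{\mathscr{U}}

\begin{document}
\begin{abstract}
A dynamical walk is a random walk whose steps are resampled at the rings of independent Poisson clocks. Its scaling limit is the Ornstein--Uhlenbeck process on Wiener space, which is a Brownian sheet in different coordinates. The sign changes of the walk are arranged along curves. It has been an open question whether a level set of the limit contains any curve at all.

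We prove that it does, and we determine the topology of the contours at all levels. Almost surely, every compact component of every level set of the Brownian sheet is a point, a Jordan curve, or a figure eight. Figure eights occur at only countably many levels. The curves admit H\"older parametrizations of every order less than $2/3$.

We prove also that if the steps have moments of all orders, then the zero lines of the dynamical walk converge, as curves, to these contours.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and Main Results}

Let $\nu$ be a probability measure on $\R$ with mean zero and variance one. Let $X_1,X_2,\ldots$ be independent right-continuous processes, each of which starts with law $\nu$ and receives a fresh sample from $\nu$ at every ring of its own rate-one Poisson clock. The \emph{dynamical walk} of Benjamini, H\"aggstr\"om, Peres, and Steif (2003), and its rescaling, are
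\begin{equation}
 S_n(t)=\sum_{i=1}^n X_i(t),\qquad
 \Sn(s,t)=\frac{S_{\lfloor ns\rfloor}(t)}{\sqrt n}.
\end{equation}
Khoshnevisan, Levin, and M\'endez-Hern\'andez (2006, Theorem 1.4) proved that
\begin{equation}\label{eq:KLM}
 \Sn\Rightarrow\U\ \text{ in }\mathscr{D}([0,1]^2),
 \quad\text{where }\ \U(s,t)=e^{-t}\beta(s,e^{2t})
\end{equation}
and $\beta$ is the Brownian sheet. The field $\U$ is the Ornstein--Uhlenbeck process on Wiener space.

Much of the work on dynamical walks concerns their zeros. Both of these papers, and also Hoffman (2006), ask whether there are infinitely many zeros at every time $t$. Here we ask how the zeros at different times fit together. The boundary of $\{\Sn>0\}$ in $(0,1)^2$ is a disjoint union of simple polygonal lines. [A ring moves all the partial sums that it affects in the same direction, so four edges never meet.] We call them the \emph{zero lines} of the walk, and we wish to know whether they survive the passage to the limit. This leads to an old question:
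\begin{equation}\label{eq:Q}
 \text{Does a level set of the Brownian sheet contain an arc?}
\end{equation}
An \emph{arc} is a homeomorphic image of $[0,1]$. A continuous function on the plane that takes both signs must vanish on a non-trivial connected set, but such a set need not contain an arc.

A good deal is known about the level sets of $\beta$; see the survey of Dalang (2003). They have Hausdorff dimension $3/2$ (Adler, 1978). Kendall (1980) proved that the component through a fixed point is a.s.\ a singleton. Dalang and Walsh (1993a,b) studied them by comparing $\beta$ locally to additive Brownian motion. Dalang and Mountford (1996) proved that an arc in a level set, if there is one, is nowhere differentiable. They later constructed Jordan curves in the level sets of additive Brownian motion (2001), and found the dimension of the boundaries of the excursion sets of both processes (2017). As far as we know, \eqref{eq:Q} has remained open for the sheet itself.

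Let $W$ be $\beta$ or $\U$, viewed as a function on $\Omega=(0,\infty)^2$, and let
\begin{equation}
 Z_q=\{z\in\Omega:\ W(z)=q\}.
\end{equation}
A \emph{contour} at level $q$ is a connected component of $Z_q$. It is \emph{trivial} if it is a singleton. A point $x$ of a contour $K$ has \emph{order} $d$ if some neighborhood of $x$ in $K$ is the union of $d$ arcs that start at $x$ and are otherwise disjoint. A \emph{figure eight} is the union of two Jordan curves that have exactly one point in common.

\begin{theorem}\label{thm:main}
Let $W$ be $\beta$ or $\U$. The following hold with probability one.
\begin{enumerate}
\item[(i)] For all $q\in\R$, every point of every non-trivial contour at level $q$ has order two or four, and at most one point of $Z_q$ has order four. In particular, every compact contour is a point, a Jordan curve, or a figure eight.
\item[(ii)] For all $q\in\R$, the set $Z_q$ contains a Jordan curve.
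\item[(iii)] The set of levels that carry a point of order four is countably infinite.
\end{enumerate}
Moreover, any given level a.s.\ carries no point of order four.
\end{theorem}

Thus the answer to \eqref{eq:Q} is ``yes.'' Indeed, each individual contour has the topology of a contour of a generic smooth function.

The main step is to show that an excursion set cannot be both long and low. Distances in the plane are measured in the maximum norm, and $B(z,r)$ is the closed square with center $z$ and radius $r$.

\begin{definition}
Fix $\theta>0$. A function $W$ is \emph{thick in $B(z,r)$} if the following holds for $W$ and also for $-W$: Whenever $q\in\R$ and the path component $U$ of $z$ in $B(z,r)\cap\{W>q\}$ meets $\partial B(z,r)$,
\begin{equation}
 \sup_U W>q+r^{\frac12+\theta}.
\end{equation}
\end{definition}

\begin{theorem}\label{thm:thick}
Let $W$ be $\beta$ or $\U$, let $\theta>0$, and let $Q\subset\Omega$ be compact. Then a.s.\ there exists $r_0>0$ such that $W$ is thick in $B(z,r)$ for all $z\in Q$ and $r\in(0,r_0]$.
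\end{theorem}

The exponent $\frac12$ cannot be lowered, because $W$ is locally H\"older continuous of every order less than $\frac12$. Recall that a \emph{bubble} is a component of $\Omega\setminus Z_q$.

\begin{corollary}\label{cor}
Let $W$ be $\beta$ or $\U$. The following hold a.s., simultaneously for all levels.
\begin{enumerate}
\item[(i)] If a bubble $U$ has compact closure in $\Omega$, then the unbounded component of $\R^2\setminus\overline U$ is bounded by a Jordan curve.
\item[(ii)] For every $\alpha<2/3$, every arc in a level set has a parametrization that is H\"older continuous of order $\alpha$.
\end{enumerate}
\end{corollary}

We now return to dynamical walks. By \eqref{eq:KLM} and Skorohod's representation, we can construct the fields so that $\Sn\to\U$ uniformly on $[0,1]^2$, almost surely. Let $\mathscr L_n$ be the family of closed zero lines of $\Sn$. Let $\mathscr L$ be the family of contours of $\U$ at level zero that are Jordan curves in $(0,1)^2$. The \emph{Fr\'echet distance} between two loops is the infimum of the uniform distances between their parametrizations. Call a loop \emph{$\e$-large} if it lies in $[\e,1-\e]^2$ and has diameter at least $\e$.

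\begin{theorem}\label{thm:walk}
Suppose $\nu$ has finite moments of all orders, and fix $\e>0$. In any coupling as above, the following holds with probability tending to one as $n\to\infty$. There is a bijection between a subfamily of $\mathscr L_n$ and a subfamily of $\mathscr L$, each of which contains all the $\e$-large loops of its family, such that corresponding loops are within Fr\'echet distance $\e$.
\end{theorem}

Uniform convergence of the fields does not suffice for this. It would allow a zero line to double back, or several zero lines to collapse onto one contour.

Here is the idea behind Theorem~\ref{thm:thick}. Following Dalang and Walsh, we replace $W$ in a small square by an additive function $f(s)+g(t)$. The error can alter connectivity at level $q$ only through saddles whose height is very close to $q$. Such saddles do occur, but we show that their number is bounded by an absolute constant, for all squares and all levels at once. An excursion set that is long and low must be much lower away from these saddles. We move to a smaller square that avoids them, and repeat until no height is left. The passage from bounds on crossings to the regularity of curves is in the spirit of Aizenman and Burchard (1999).

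\section{On Local Additivity}\label{sec:add}

In this section and the next, ``component'' means path component. Rectangles have sides parallel to the axes.

\subsection{Additive Functions}
Let $R$ be a closed rectangle and let $Y(s,t)=f(s)+g(t)$ on $R$. We assume that $f$ and $g$ are both continuous, or are both right-continuous step functions. Given $a=(s^*,t^*)\in R$ and $\lambda<Y(a)$, let $I\times\{t^*\}$ and $\{s^*\}\times J$ be the longest horizontal and vertical segments through $a$ in $R\cap\{Y>\lambda\}$. Their union is the \emph{$\lambda$-cross} of $a$. The next observation is essentially due to Dalang and Walsh (1993b).

\begin{lemma}\label{lem:cross}
Suppose $Y\le Y(a)$ on the $\lambda$-cross of $a$. Then $f\le f(s^*)$ on $I$, $g\le g(t^*)$ on $J$, and the component of $a$ in $R\cap\{Y>\lambda\}$ is contained in $I\times J$.
\end{lemma}

\begin{proof}
The two inequalities restate the hypothesis. In the continuous case, let $s$ be an endpoint of $I$ that is not in $I$. Then $Y(s,t)\le Y(s,t^*)\le\lambda$ for all $t\in\overline J$. The same holds with the coordinates exchanged, so $Y\le\lambda$ on the relative boundary of $I\times J$ in $R$. For step functions, apply this argument to the steps adjacent to $I$ and $J$, on which $f<f(s^*)$ and $g<g(t^*)$. It shows that $Y\le\lambda$ on a frame around $I\times J$, corners included.
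\end{proof}

Note that $Y$ attains its maximum on each component of $R\cap\{Y>\lambda\}$, and that Lemma~\ref{lem:cross} applies to any point where it does so.

\subsection{Regular Squares}
Let $W$ be $\beta$, $\U$, or $\Sn$. In the first two cases we put $n=\infty$. In the third we assume that $\nu$ has moments of all orders. Fix $\theta\in(0,\frac1{100}]$ and set $k=6000$.

Let $\d$ be a negative power of $2$. A \emph{$\d$-square} is a closed square of side $4\d$ with corners in $\d\mathbf Z^2$. If its lower-left corner is $(s_0,t_0)$, then we define on it
\begin{equation}
\begin{gathered}
 f(s)=W(s,t_0)-W(s_0,t_0),\qquad g(t)=W(s_0,t),\\
 Y(s,t)=f(s)+g(t),\qquad \eta=\d^{3/4}.
\end{gathered}
\end{equation}
In all three models $s\mapsto W(s,\cdot)$ has independent increments. Hence $f$ and $g$ are independent.

Divide each side into $N=\lceil\d^{-1/20}\rceil$ closed \emph{grid intervals} of length $\ell=4\d/N$. A product $I\times J$ of grid intervals is a \emph{cell}. It is \emph{$q$-critical} if at least one of the numbers
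\begin{equation}\label{eq:saddle}
 \min_I f+\max_J g,\qquad \max_I f+\min_J g
\end{equation}
is within $2\eta$ of $q$.

\begin{definition}
A $\d$-square is \emph{regular} if:
\begin{enumerate}
\item[(R1)] $|W-Y|\le\eta$ on the square;
\item[(R2)] $f$ and $g$ oscillate by at most $\d^{0.52}$ on every grid interval;
\item[(R3)] $f$ and $g$ oscillate by more than $2\d^{\frac12+\theta}$ on every interval of length $\d^{1+\theta}$;
\item[(R4)] for every $q\in\R$, at most $k$ cells are $q$-critical.
\end{enumerate}
\end{definition}

A square is regular for $W$ if and only if it is regular for $-W$.

\begin{proposition}\label{pr:reg}
For every compact $Q\subset\Omega$ there is a constant $A$, independent of $n$ and $\d$, such that each $\d$-square in $Q$ with $\d\ge n^{-5/8}$ is regular with probability at least $1-A\d^3$.
\end{proposition}

\begin{proof}
We may assume that $\d$ is small. Note that $n^{-1/2}\le\d^{4/5}$ and that $\sqrt\ell$ has order $\d^{0.525}$. The value of $A$ may change from line to line.

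\emph{Step 1. Moments.}
Consider a rectangle $[s_0,s_0+a]\times[t_0,t_0+b]$ with $s_0\ge0$, $a\ge1/n$, and $b\le1$. Put $F(s,t)=W(s,t)-W(s_0,t)$. We claim that for all $p\ge2$,
\begin{equation}\label{eq:mom}
\begin{split}
 \big\|\sup_s|F(s,t_0)|\,\big\|_p&\le A_p\sqrt a,\\
 \big\|\sup_{s,t}|F(s,t)-F(s,t_0)|\,\big\|_p&\le A_p\big(\sqrt{ab}+n^{-1/2}\big).
\end{split}
\end{equation}
The first bound follows from the inequalities of Doob and Rosenthal. For $\beta$ the second follows by scaling. For $\U$ and $\Sn$ let
\[
 M(s,t)=e^{t-t_0}F(s,t)-F(s,t_0).
\]
This is a martingale in $t$, and $\sup_t|M(s,t)|$ is a submartingale in $s$. Two applications of Doob's inequality give
\[
 \big\|\sup|M|\,\big\|_p\le4\|M(s_0+a,t_0+b)\|_p.
\]
For $\U$ the last variable is centered normal with variance $O(ab)$. For $\Sn$ it is a sum of at most $2na$ i.i.d.\ centered terms, whose $j$th absolute moments are $O(bn^{-j/2})$ for each $j\ge2$. By Rosenthal's inequality its norm is
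\[
 O\big(\sqrt{ab}+n^{-1/2}(nab)^{1/p}\big)=O\big(\sqrt{ab}+n^{-1/2}\big).
\]
Since $F(s,t)-F(s,t_0)=e^{t_0-t}M(s,t)-(1-e^{t_0-t})F(s,t_0)$, this proves \eqref{eq:mom}.

It follows that $\sup|W-Y|$ has $L^p$-norm $O(\d^{4/5})$. The oscillations in (R2) have $L^p$-norm $O(\d^{0.525})$. [For $g$, use a rectangle whose left side is on the axis $s=0$, where $W$ vanishes.] By Markov's inequality with $p$ large, (R1) and (R2) fail with probability $O(\d^3)$.

\emph{Step 2. Anti-concentration.}
Let $\varphi$ be $f$ or $g$. Let $v\ge2/n$, and let $m^*$ be the maximum or the minimum of $\varphi$ over $[u+v,u+2v]$. We claim that for all $y\in\R$ and $w\ge n^{-1/2}$,
\begin{equation}\label{eq:anti}
 \P\big\{|m^*-y|\le w\ \big|\ \varphi(x),\,x\le u\big\}\le \frac{Aw}{\sqrt v}.
\end{equation}
If $\varphi$ has independent increments, then $m^*$ is $\varphi(u+v)-\varphi(u)$ plus a conditionally independent term. In that case \eqref{eq:anti} follows from the Berry--Esseen theorem.

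If $\varphi=g$ and $W=\U$, then $g$ is an Ornstein--Uhlenbeck process. Given its driving noise after time $u+v$, $m^*$ is an increasing function of $g(u+v)$ with slope at least $e^{-v}$. The conditional law of $g(u+v)$ is normal with variance of order $v$, whence \eqref{eq:anti}.

Finally let $\varphi=g$ and $W=\Sn$. Let $G$ be the set of $i\le ns_0$ whose clocks ring in $(u,u+v]$ but not in $(u+v,u+2v]$. Given the clocks and the history up to time $u$, $m^*$ is $n^{-1/2}\sum_{i\in G}X_i(u+v)$ plus an independent term, and the summands are i.i.d.\ with law $\nu$. The Berry--Esseen theorem gives the bound $Aw\sqrt n\,(1+|G|)^{-1/2}$. Now $|G|$ is independent of the history and is binomial with mean at least $nv/A$. Since $\E[(1+|G|)^{-1}]\le1/\E|G|$, we obtain \eqref{eq:anti}.

\emph{Step 3. Condition (R3).}
If (R3) fails, then $f$ or $g$ oscillates by at most $2\d^{\frac12+\theta}$ on one of $O(\d^{-\theta})$ fixed intervals of length $\frac12\d^{1+\theta}$. Cut that interval into $2m$ equal pieces. The maxima over the even-numbered pieces are all within $2\d^{\frac12+\theta}$ of the initial value. By \eqref{eq:anti} this has probability at most $A_m\d^{m\theta/2}$. We choose $m\ge8/\theta$.

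\emph{Step 4. Condition (R4).}
Suppose more than $k$ cells are $q$-critical for some $q$. Then more than $52^2$ of them are critical on account of the same expression in \eqref{eq:saddle}. Write that expression as $a_i+b_j$ for the cell in column $i$ and row $j$. These cells occupy at least $52$ columns or at least $52$ rows. The two cases are treated alike, so consider the first.

We can select cells $(i_1,j_1),\ldots,(i_{26},j_{26})$ such that $i_{m+1}\ge i_m+2$ and
\[
 |a_{i_m}+b_{j_m}-a_{i_1}-b_{j_1}|\le4\eta\qquad(2\le m\le26).
\]
This event does not involve $q$. Condition on $g$, apply \eqref{eq:anti} $25$ times with $v=\ell$, and sum over the choices of cells. The resulting bound is
\[
 AN^{52}\big(\eta/\sqrt\ell\big)^{25}\le A\d^{-2.6+5.625}\le A\d^3.
\]
This completes the proof.
\end{proof}

A compact set contains $O(\d^{-2})$ $\d$-squares. Hence, for $\beta$ and $\U$, the Borel--Cantelli lemma shows that a.s.\ all of them are regular once $\d$ is small.

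\subsection{Bridges}\label{sub:bridge}
Fix a regular $\d$-square, a rectangle $R$ that is a union of its cells, and a level $q$. Put
\begin{equation}
 \lambda=q+\eta,\qquad\lambda'=q-2\eta.
\end{equation}
By (R1), the following inclusions hold inside the square:
\begin{equation}\label{eq:incl}
 \{Y>\lambda\}\subseteq\{W>q\},\qquad
 \{W>q-\eta\}\subseteq\{Y>\lambda'\}.
\end{equation}
Let $V$ be a component of $R\cap\{Y>\lambda\}$, and let $a$ maximize $Y$ on $V$. A \emph{bridge} from $a$ is a horizontal or vertical segment in $R\cap\{Y>\lambda'\}$ that joins $a$ to a point $b$ with $Y(b)>Y(a)$. If there is no bridge, then Lemma~\ref{lem:cross} applies to the $\lambda'$-cross of $a$. A bridge must leave $V$, so it contains points where $Y\le\lambda$.

\begin{lemma}\label{lem:bridge}
Suppose $Y(a)>\lambda+\d^{0.52}$. Then every point of a bridge from $a$ at which $Y\le\lambda$ lies in a $q$-critical cell of $R$.
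\end{lemma}

\begin{proof}
Write $a=(s^*,t^*)$, and suppose that the bridge is horizontal. Let $I\times J$ be a cell of $R$ that contains the given point. By (R2), $\{s^*\}\times J\subseteq V$. Therefore $g(t^*)=\max_Jg$. By (R2) again, $I\times\{t^*\}$ contains neither endpoint of the bridge, so it is contained in the bridge. Thus $\lambda'<\min_If+\max_Jg\le\lambda$. A vertical bridge leads in the same way to the second expression in \eqref{eq:saddle}.
\end{proof}

\section{Proof of Theorem~\ref{thm:thick}}

It suffices to consider $\theta\le\frac1{100}$. The following deterministic lemma is one step of the iteration. It applies to all three models.

\begin{lemma}\label{lem:step}
The following holds for all $r$ below a threshold that depends only on $\theta$. Suppose $B(z,r)$ lies in a regular $\d$-square, where $\d/2<r\le\d$. Let $U$ be a union of components of $B(z,r)\cap\{W>q\}$, each of which meets $\partial B(z,r)$. Suppose that $W\le q+r^{\frac12+\theta}$ on $U$, and put $r'=r/(40k)$. Then the set
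\begin{equation}\label{eq:high}
 \big\{w\in U\cap B(z,r/2):\ W(w)>q+(r')^{\frac12+\theta}\big\}
\end{equation}
can be covered by $k$ squares of radius $r'$.
\end{lemma}

\begin{proof}
Write $h=\d^{\frac12+\theta}$ and $L=\d^{1+\theta}$. Choose a rectangle $R$ made of cells such that $B(z,3r/4)\subseteq R\subseteq B(z,r)$. Let $w$ belong to the set \eqref{eq:high}. Since $\frac12+\theta<0.52$ and $r$ is small, $Y(w)>\lambda+\d^{0.52}$. Let $V$ be the component of $w$ in $R\cap\{Y>\lambda\}$, and let $a$ maximize $Y$ on $V$.

By \eqref{eq:incl}, $V\subseteq U$. Hence $\lambda<Y\le\lambda+h$ on $V$. By (R3), both arms of the $\lambda$-cross of $a$ have length at most $L$. Lemma~\ref{lem:cross} then gives $|w-a|\le L$.

Suppose there is no bridge from $a$. Then $Y$ oscillates by at most $h+3\eta\le2h$ on the $\lambda'$-cross of $a$. By (R3) and Lemma~\ref{lem:cross}, the component of $w$ in $R\cap\{Y>\lambda'\}$ has diameter at most $L$. But $w$ is joined to $\partial B(z,r)$ in $\{W>q\}$, so by \eqref{eq:incl} this component has diameter at least $r/4>L$.

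Therefore a bridge exists. Since it leaves the $\lambda$-cross, it has a point within $2L$ of $a$ where $Y\le\lambda$. By Lemma~\ref{lem:bridge}, $w$ is within $3L$ of a $q$-critical cell. There are at most $k$ such cells, and $3L+\ell\le r'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thick}]
By Proposition~\ref{pr:reg}, we may assume that all sufficiently small $\d$-squares near $Q$ are regular. Suppose that thickness fails in $B(z,r)$, where $z\in Q$ and $r$ is small. Replacing $W$ by $-W$ if necessary, we find a level $q$ and a component $U$ of $B(z,r)\cap\{W>q\}$ with two properties: $U$ contains a path $\gamma$ from $z$ to $\partial B(z,r)$, and $W\le q+r^{\frac12+\theta}$ on $U$.

Let $\rho_j=r(40k)^{-j}$. We construct points $z_j\in\gamma$ such that
\begin{equation}\label{eq:ind}
 B(z_j,\rho_j)\subseteq B(z,r)\quad\text{and}\quad
 W\le q+\rho_j^{\frac12+\theta}\ \text{ on }U\cap B(z_j,\rho_j).
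\end{equation}
Start with $z_0=z$, and suppose that $z_j$ has been found. The set $U\cap B(z_j,\rho_j)$ is a union of components of $B(z_j,\rho_j)\cap\{W>q\}$. Each of them meets $\partial B(z_j,\rho_j)$, because $U$ is path connected and meets $\partial B(z,r)$. Thus Lemma~\ref{lem:step} applies, and provides $k$ squares of radius $\rho_{j+1}$.

The function $x\mapsto|x-z_j|$ takes every value in $[0,\rho_j/4]$ on $\gamma$. Given any $2k$ points of the plane, the values within $2\rho_{j+1}$ of their distances to $z_j$ have total length at most $8k\rho_{j+1}=\rho_j/5$. So there exists $z_{j+1}\in\gamma\cap B(z_j,\rho_j/4)$ at distance more than $2\rho_{j+1}$ from all of those points. We include the centers of the $k$ squares among them. Then \eqref{eq:ind} holds for $j+1$.

It follows from \eqref{eq:ind} that $W(z_j)\to q$. This is impossible, since $\min_\gamma W>q$.
\end{proof}

For the walk, the iteration has to stop before it reaches the lattice scale. What saves the argument is that the walk is \emph{exactly} additive in most squares of side much less than $n^{-1/2}$.

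\begin{proposition}\label{pr:walk}
Suppose $\nu$ has moments of all orders, $\theta=\frac1{100}$, and $Q\subset(0,1)^2$ is compact. There is a constant $A$ such that for all small $r_0$ and large $n$, the following holds with probability at least $1-Ar_0-An^{-1/5}$: $\Sn$ is thick in $B(z,r)$ for all $z\in Q$ and $r\in[n^{-1/2},r_0]$.
\end{proposition}

\begin{proof}
Outside an event of probability $Ar_0$, all $\d$-squares near $Q$ with $n^{-5/8}\le\d\le2r_0$ are regular.

Mark the point $(i/n,t)$ whenever $X_i$ jumps at time $t$. If $n^{-3/5}\le\d\le80kn^{-3/5}$, then the number of marks in a $\d$-square is dominated by a Poisson variable of mean $O(n^{-1/5})$. There are $O(n^{6/5})$ such squares. So, outside an event of probability $An^{-1/5}$, none has more than six marks.

Suppose thickness fails, and run the preceding construction. Let $j$ be the last index with $\rho_j\ge n^{-3/5}$. When choosing $z_{j+1}$, include the marks in $B(z_j,\rho_j)$ among the $2k$ points to be avoided. Then $B=B(z_{j+1},\rho_{j+1})$ has no marks, so $\Sn$ is additive on $B$. For large $n$, $B$ lies in a regular $\d$-square with $\d/2<\rho_{j+1}\le\d$.

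Let $V$ be the component of $z_{j+1}$ in $B\cap\{\Sn>q\}$. By \eqref{eq:ind}, (R1), and (R3), horizontal and vertical segments in $V$ have length at most $\d^{1+\theta}$. Apply Lemma~\ref{lem:cross} to $\Sn$ itself to see that $V$ has diameter at most $\d^{1+\theta}<\rho_{j+1}$. But $V$ meets $\partial B$, which is a contradiction.
\end{proof}

\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor}}

In this section $W$ is $\beta$ or $\U$. We discard a null set so that Theorem~\ref{thm:thick}, and the regularity of small squares, hold for all rational $\theta\in(0,\frac1{100}]$ and all compact sets.

\subsection{Background on Plane Topology}
A \emph{continuum} is a compact connected set. A \emph{triod} is the union of three arcs that start at one point, its \emph{center}, and are otherwise disjoint. We use the following classical facts. See Kuratowski (1968) for (T1)--(T3), Moise (1977, Chapter 10) for (T4), and Moore (1928) for (T5).
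\begin{enumerate}
\item[(T1)] If a closed subset of a closed disc separates two points, then so does one of its components.
\item[(T2)] Let $F$ be a closed subset of a closed disc. Let $C$ and $C'$ be disjoint continua in the disc such that no component of $F$ meets both. Then $C$ and $C'$ are separated in the disc by an arc or a Jordan curve that avoids $F\cup C\cup C'$.
\item[(T3)] Let $K$ be a connected, locally compact metric space. Every component of a compact proper subset of $K$ meets the boundary of that subset. If $K$ is locally connected, then it is locally arcwise connected.
\item[(T4)] Every finite graph embedded in the plane is mapped to a polygonal one by some homeomorphism of the plane.
\item[(T5)] Every family of disjoint triods in the plane is countable.
\end{enumerate}

\subsection{Local Connectedness}

\begin{lemma}\label{lem:finite}
For every $q$ and every closed rectangle $R\subset\Omega$, only finitely many components of $Z_q\cap R$ join two opposite sides of $R$.
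\end{lemma}

\begin{proof}
Let $C_1,\ldots,C_m$ be distinct components that join the bottom to the top. Label them so that they contain points $x_1,\ldots,x_m$ of the bottom side, in order from left to right. By (T2), an arc or a Jordan curve in $R\setminus Z_q$ separates $C_i$ from $C_{i+1}$. It meets both the top side and the segment $(x_i,x_{i+1})$. Let $G_i$ be the component of $R\setminus Z_q$ that contains it. The continua $C_i$ separate $G_1,\ldots,G_{m-1}$ from one another, and from the vertical sides of $R$.

Apply Theorem~\ref{thm:thick}, with a fixed small $r$, at a point of $G_i$ on the horizontal midline of $R$. It gives a point of $G_i$, within $r$ of the midline, where $|W-q|>r^{\frac12+\theta}$. By uniform continuity, $G_i$ contains a square whose size does not depend on $i$ or $m$. Hence $m$ is bounded.
\end{proof}

\begin{lemma}\label{lem:lc}
Every contour is locally arcwise connected.
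\end{lemma}

\begin{proof}
Let $K$ be a non-trivial contour at level $q$. Let $z\in K$, and let $B=B(z,r)\subset\Omega$ be too small to contain $K$. Each component of $K\cap B$ is a component of $Z_q\cap B$, and it meets $\partial B$ by (T3). If it also meets $B(z,r/2)$, then it contains a continuum that joins the long sides of one of the four $2r\times(r/2)$ rectangles along the sides of $B$. By Lemma~\ref{lem:finite} only finitely many components do this. They are closed, so the one that contains $z$ is a neighborhood of $z$ in $K$.

Thus every point of $K$ has arbitrarily small connected neighborhoods. So $K$ is locally connected, and (T3) applies.
\end{proof}

This already answers \eqref{eq:Q}. We go on to determine the shapes of the contours.

\subsection{Branch Points}
A \emph{branch point} of $Z_q$ is the center of a triod in $Z_q$.

\begin{lemma}\label{lem:branch}
Almost surely, every $Z_q$ has at most one branch point, and only countably many levels have one. A given level a.s.\ has none.
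\end{lemma}

\begin{proof}
For a continuous function $F$ and a closed rational square $R\subset\Omega$, let $T_R(F)$ be the set of $q$ such that $R\cap\{F=q\}$ contains a triod. By (T5) this set is countable.

Let $R$ and $R'$ be disjoint. Choose a smooth function $\phi$, with compact support in $\Omega$, that equals one on $R$ and zero on $R'$. It belongs to the Cameron--Martin space of $W$. Therefore $W=W'+\xi\phi$, where $\xi$ is a non-degenerate normal variable independent of $W'$. If $T_R(W)$ meets $T_{R'}(W)$, then $\xi$ lies in the countable set of differences $T_{R'}(W')-T_R(W')$. This has probability zero. Similarly $\P\{q\in T_R(W)\}=0$ for each fixed $q$. [These events are analytic sets of functions, hence universally measurable.]

Two branch points at one level would give triods in two disjoint rational squares. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:12}
A point $x$ of a non-trivial contour $K$ that is not a branch point has order one or two.
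\end{lemma}

\begin{proof}
Choose an arc $\alpha\subseteq K$ that contains $x$ and has no branch point. If possible, choose it so that $x$ is not an endpoint. Suppose $\alpha$ is not a neighborhood of $x$ in $K$. By Lemma~\ref{lem:lc}, some $y\in K\setminus\alpha$ is joined to $x$ by an arc of $K$ that misses the endpoints of $\alpha$ other than $x$. Consider the first point of that arc on $\alpha$. If it is not an endpoint of $\alpha$, then it is a branch point. Otherwise it is $x$, and $\alpha$ can be continued through $x$. Both cases contradict the choice of $\alpha$.
\end{proof}

\subsection{The Two Sides of a Contour}
Let $K$ be a contour at level $q$. A \emph{chart} is a closed topological disc $\Delta\subset\Omega$, identified with $[-1,1]^2$ in such a way that $K\cap\Delta$ is the \emph{axis} $[-1,1]\times\{0\}$. By (T4), every arc of $K$ whose points all have order two is the axis of a chart.

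An \emph{upper $\e$-companion} of the axis is a path in $[-1,1]\times(0,\e]$ that avoids $Z_q$ and joins the left side to the right side. Lower companions are defined in the same way. Both kinds exist for every $\e\in(0,1)$. To see this, apply (T2) to the two long sides of $[-1,1]\times[0,\e]$, and likewise below the axis. The \emph{sign} of a companion is the sign of $W-q$ on it.

\begin{lemma}\label{lem:sides}
In each chart, if $\e$ is small, then all upper $\e$-companions have one sign and all lower $\e$-companions have the other.
\end{lemma}

\begin{proof}
Let $x$ be the center of the chart. Choose a small $r$ such that $B(x,r)$ is in the interior of $\Delta$, and put $h=r^{\frac12+\theta}$. Choose $\e$ so that $|W-q|<h/2$ on the strip $[-1,1]\times[-\e,\e]$.

Suppose an upper and a lower companion are both negative. Then $W<q-c$ on both, for some $c\in(0,h/2)$. The component of $x$ in $B(x,r)\cap\{W>q-c\}$ reaches $\partial B(x,r)$ along the axis. It cannot cross the companions, so it stays in the strip. Thus $W<q-c+h$ on it, contrary to Theorem~\ref{thm:thick}. For two positive companions, consider $-W$.
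\end{proof}

\begin{lemma}\label{lem:even}
\begin{enumerate}
\item[(i)] No point of a contour has odd order.
\item[(ii)] If a contour at level $q$ is a Jordan curve, then it lies between two Jordan curves, arbitrarily close to it, with $W>q$ on one and $W<q$ on the other.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $x\in K$ has order $d$. By (T4) we can identify a neighborhood of $x$ with a disc in which $K$ consists of $d$ radii. They cut the disc into $d$ sectors; when $d=1$ the sector is a slit disc. Fix a chart about the middle half of each radius.

In a given sector, apply (T2) to the union of the radii and to the set of points of the sector at distance at least $\e$ from them. The separating curve avoids $Z_q$, so $W-q$ has constant sign on it. It contains a companion along each of the two sides of the sector. Hence these two sides have the same sign. By Lemma~\ref{lem:sides} the sign changes across each radius, so $d$ is even.

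For (ii), identify the contour with the unit circle. Apply (T2) to it and to each of the circles of radii $1\pm\e$. This gives a Jordan curve that avoids $Z_q$ and winds around each of the two thin annuli. These curves contain companions on opposite sides of a fixed chart, so they have opposite signs.
\end{proof}

\subsection{At Most Four Arms}
We now know that every point of a non-trivial contour has order two, except possibly for one branch point. To analyze that point we return to \S\ref{sec:add}.

\begin{lemma}\label{lem:five}
Almost surely, no level set contains five arcs that start at one point and are otherwise disjoint.
\end{lemma}

\begin{proof}
Brownian motion a.s.\ takes different values at different local maxima, and so does the Ornstein--Uhlenbeck process. We may assume that this holds for the functions $f$ and $g$ of every $\d$-square, restricted to any interval between grid points.

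Suppose five such arcs start at $p\in Z_q$. Then $p$ is the branch point of $Z_q$, and all their other points have order two. Stop the arcs at the boundary of a small square about $p$. They cut that square into five sectors.

\emph{Step 1. Choice of a scale.}
Take $\theta=10^{-7}$, let $\d$ be very small, and choose a regular $\d$-square that contains $B(p,\d)$. Consider the annuli
\[
 \big\{x:\ \d^{5\theta}\rho\le|x-p|\le2\rho\big\},
 \qquad \rho=\d^{1+10\theta i},\quad 1\le i\le k+1.
\]
Here $\rho\ge\d^{1.01}$, and the annuli are more than $\ell$ apart. By (R4), one of them meets no $q$-critical cell. Fix its $\rho$, and put
\[
 D=B(p,\d^{5\theta}\rho),\qquad h=(\rho/10)^{\frac12+\theta}.
\]
Let $R$ be a rectangle made of cells with $B(p,\rho)\subseteq R\subseteq B(p,2\rho)$. Every $q$-critical cell of $R$ lies in $D$. As $\d\to0$, each of $\eta$, $\d^{0.52}$, and $(\d^{5\theta}\rho)^{\frac12-\theta}$ is $o(h)$. By (R1) and the H\"older continuity of $W$, we may therefore assume that
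\begin{equation}\label{eq:D}
 \eta\le\d^{0.52}\le h/10,\qquad |Y-q|\le h/10\ \text{ on }D.
\end{equation}

\emph{Step 2. Two bridges.}
Before it leaves $B(p,\rho/2)$, each of the five arcs has a subarc of diameter at least $\rho/4$ that avoids $p$. Take a positive companion of this subarc, so close to it that it is joined to $p$ in $B(p,\rho)\cap\{W>q-\eta\}$. The companion lies in a sector adjacent to its arc. Each sector is adjacent to two arcs, so at least three sectors contain such a companion.

Apply Theorem~\ref{thm:thick} with $r=\rho/10$ to these companions. We obtain points $w_1,w_2,w_3\in B(p,\rho)$, in different sectors, with $W(w_i)>q+h$. Let $V_i$ be the component of $w_i$ in $R\cap\{Y>\lambda\}$. By \eqref{eq:incl} the $V_i$ are distinct, and they all lie in one component of $R\cap\{Y>\lambda'\}$. Let $a_i=(s_i,t_i)$ maximize $Y$ on $V_i$. Then $Y(a_i)\ge q+0.9h$, and $s_i$ and $t_i$ are local maxima of $f$ and $g$ on the sides of $R$.

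If neither $a_i$ nor $a_j$ has a bridge, then Lemma~\ref{lem:cross}, applied to both at level $\lambda'$, gives $f(s_i)=f(s_j)$ and $g(t_i)=g(t_j)$. This forces $a_i=a_j$. We may thus assume that $a_1$ and $a_2$ have bridges $\sigma_1$ and $\sigma_2$, and that $Y(a_1)\le Y(a_2)$.

By Lemma~\ref{lem:bridge}, $\sigma_i$ meets $D$, and $Y>\lambda$ on $\sigma_i\setminus D$. By \eqref{eq:D} its endpoints are outside $D$. So both bridges pass all the way across $D$. Exchanging the coordinates if necessary, assume that $\sigma_1$ is horizontal.

\emph{Step 3. The contradiction.}
Suppose $\sigma_2$ is vertical. Then $x=(s_2,t_1)$ lies in $\sigma_1\cap D$. For every $(s,t_1)\in\sigma_1$, additivity gives
\[
 Y(s,t_2)=Y(s,t_1)+Y(a_2)-Y(x)>\lambda'+0.8h>\lambda.
\]
Hence the translate of $\sigma_1$ to height $t_2$, which passes through $a_2$, lies in $V_2$. But $Y(s_1,t_2)=Y(a_1)+Y(a_2)-Y(x)>Y(a_2)$. This contradicts the choice of $a_2$.

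Suppose $\sigma_2$ is horizontal. By \eqref{eq:D}, $g$ oscillates by at most $h/5$ between $t_1$ and $t_2$. So $(s_1,t_2)\in V_1$ and $(s_2,t_1)\in V_2$. It follows that $g(t_1)=g(t_2)$, and hence that $t_1=t_2$. The two bridges thus lie on one line. On the side of $D$ that contains $a_1$, the parts of $\sigma_1\setminus D$ and $\sigma_2\setminus D$ overlap. Therefore $V_1$ contains an endpoint of $\sigma_2$. That endpoint is not $a_2$, because $V_1\ne V_2$. At the other endpoint, $Y>Y(a_2)\ge Y(a_1)$. This contradicts the choice of $a_1$.
\end{proof}

\subsection{Completion of the Proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:branch}, \ref{lem:12}, and~\ref{lem:even}, all points of non-trivial contours at level $q$ have order two, except for at most one branch point $p$. Let $K$ be the contour through $p$.

The set $K\setminus\{p\}$ is a one-dimensional manifold without boundary, and it is closed in $\Omega\setminus\{p\}$. Because $K$ is connected and locally connected, each component of $K\setminus\{p\}$ has $p$ in its closure. So each component is an open arc, and each of its ends either tends to $p$ or leaves every compact subset of $\Omega$. By Lemma~\ref{lem:five}, the total number $d$ of ends that tend to $p$ is at most four. Hence $p$ has order $d$. Since $p$ is a branch point, $d\ge3$, and Lemma~\ref{lem:even} gives $d=4$. This proves (i). Lemma~\ref{lem:branch} gives the countability in (iii), as well as the assertion about a given level.

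It remains to produce Jordan curves and figure eights. Let $R=[1,2]^2$, $a=(\frac54,\frac32)$, and $b=(\frac74,\frac32)$. Consider the event that:
\begin{itemize}
\item $W<-3$ on $\partial R$, and $W>3$ at $a$ and at $b$;
\item $W>-1$ on the segment $[a,b]$, and $W<1$ on $\{\frac32\}\times[1,2]$.
\end{itemize}
It has positive probability, because the law of $W|_R$ has full support. The fields $2^{-j}W(4^js,t)$, $j\ge0$, form a stationary Gaussian sequence whose covariances tend to zero. By ergodicity, the event occurs for infinitely many of them. Fix such a $j$, and rescale $R$, $a$, and $b$ accordingly.

If $|q|\le2^j$, then $Z_q$ separates $a$ from $\partial R$. By (T1), so does a compact contour. By (i), that contour contains a Jordan curve. This proves (ii).

Now let $q$ be the supremum of $\min_\gamma W$ over all paths $\gamma$ from $a$ to $b$ in $R$. Then $|q|\le2^j$, and $Z_q$ separates $a$ from $b$ in $R$. So does some contour $K\subset R$. If $K$ were a Jordan curve, then Lemma~\ref{lem:even}(ii) would give a Jordan curve that separates $a$ from $b$ and on which $W<q$. That contradicts the definition of $q$. So $K$ is a figure eight. Different values of $j$ give disjoint rectangles, and therefore different levels by (i). This proves (iii).
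\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(i) Let $F$ be the unbounded component of $\R^2\setminus\overline U$. Then $\partial F\subseteq\partial U\subseteq Z_q$, and $\partial F$ separates $U$ from $F$. By (T1), so does one of its components. By Theorem~\ref{thm:main} that component is a finite graph, so it contains a Jordan curve $\Gamma$ that separates $U$ from $F$. Every point of $\partial F$ lies in $\overline U\cap\overline F$. Hence $\partial F=\Gamma$.

(ii) We work in a fixed compact rectangle, with the grid of small dyadic mesh $r$. Put $w=r^{\frac12-\theta}$. Given a horizontal grid line and $y\in w\mathbf Z$, let $H$ count the grid points on the line at which $|W-y|\le2w$. By the Markov property of Brownian motion, $\E[H^m]\le A_m(w/r)^m$ for every $m$. By the Borel--Cantelli lemma, a.s.\ for all small $r$, we have $H\le r^{-\frac12-2\theta}$ for all lines and all $|y|\le1/r$. By H\"older continuity, each level set therefore meets $O(r^{-\frac32-2\theta})$ grid squares.

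Cut a given arc in $Z_q$ into consecutive pieces of diameter $4r$, with one remainder. At most two pieces contain a branch point. Each of the other full pieces contains a subarc that joins the long sides of a $7r\times r$ or $r\times7r$ grid rectangle, and stays at distance at least $r$ from its short sides. We can take these subarcs to be disjoint, and to meet the long sides only at their endpoints.

Suppose $m$ of them cross the same rectangle. They cut it into $m+1$ regions. By Lemma~\ref{lem:sides}, at least $m/2$ regions contain a positive companion that runs through the middle of the rectangle. By Theorem~\ref{thm:thick} with radius $r/4$, and by H\"older continuity, each such region contains a square of radius $r^{1+3\theta}$. Comparing areas gives $m=O(r^{-6\theta})$.

The number of pieces is thus $O(r^{-\frac32-8\theta})$. A curve that can be cut into $O(r^{-\kappa})$ pieces of diameter at most $r$, for all small $r$, has H\"older parametrizations of all orders less than $1/\kappa$ (Aizenman and Burchard, 1999, \S2). Since $\theta$ is arbitrarily small, (ii) follows.
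\end{proof}

\section{Proof of Theorem~\ref{thm:walk}}

Let $Q=[\e/2,1-\e/2]^2$ and $\theta=\frac1{100}$, and fix a small $r_0$. Call $n$ \emph{good} if the conclusion of Proposition~\ref{pr:walk} holds for $\Sn$. We prove that a.s.\ the bijection exists for all large good $n$. The upper limit of the probability of failure is then at most $Ar_0$, and we can let $r_0\to0$.

Fix a realization such that $\Sn\to\U$ uniformly, and such that all points of non-trivial contours of $\U$ at level zero have order two. Consider a chart in $Q$ for one of these contours. A \emph{$\tau$-crossing} is a subarc of a zero line of $\Sn$ that lies in the strip $[-1,1]\times[-\tau,\tau]$, joins its left and right sides, and meets those sides only at its endpoints.

\begin{lemma}\label{lem:one}
For each such chart there exists $\tau>0$ such that, for all large good $n$, there is at most one $\tau$-crossing.
\end{lemma}

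\begin{proof}
Choose $r\le r_0$ so that $B(z,r)$ is in the interior of the chart for all $z\in\{0\}\times[-\frac12,\frac12]$. Put $h=r^{\frac12+\theta}$. Choose $\tau<\frac12$ so that $|\U|<h/4$ on the strip. For large $n$, $|\Sn|<h/2$ there.

Two distinct crossings have disjoint interiors. Run a path closely alongside one of them, between the two, from a point $z\in\{0\}\times[-\tau,\tau]$ to $\partial B(z,r)$. It lies either in $\{\Sn>0\}$ or in $\{\Sn\le0\}$. No path in either set can cross a zero line. Hence the corresponding path component of $z$ in $B(z,r)$ stays in the strip, where $|\Sn|<h/2$.

In the first case this contradicts thickness at level zero. In the second case, note that $\Sn$ takes finitely many values. So $\{\Sn\le0\}=\{-\Sn>-c\}$ for some $c\in(0,h/2)$, and thickness is contradicted again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walk}]
By Lemma~\ref{lem:finite}, $\mathscr L$ has finitely many $\e$-large loops. Let $\Gamma$ be one of them, and identify it with the unit circle by (T4). For large $n$, $\Sn$ has opposite strict signs near the two curves of Lemma~\ref{lem:even}(ii). So some closed zero line separates those curves. Letting the two curves approach $\Gamma$ slowly, we obtain loops $\Gamma_n\in\mathscr L_n$ that wind once around the origin and lie in annuli that shrink to $\Gamma$.

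Divide the circle into $m$ equal arcs, and take the annular sectors about them as charts. By Lemma~\ref{lem:one}, for large good $n$, $\Gamma_n$ crosses each sector exactly once. Hence the lifted angle along the positively oriented loop $\Gamma_n$ never decreases by more than $4\pi/m$. It is therefore uniformly within $5\pi/m$ of the lift of a homeomorphism of the circle. Since $m$ is arbitrary, $\Gamma_n\to\Gamma$ in Fr\'echet distance along good $n$.

Match $\Gamma_n$ with $\Gamma$. Distinct loops of $\mathscr L$ are disjoint, so this matching is one-to-one for large $n$.

Suppose that for infinitely many good $n$ some $\e$-large loop $\Gamma_n'\in\mathscr L_n$ is unmatched. Along a subsequence, $\Gamma'_n$ converges in the Hausdorff metric to a continuum $C\subseteq Z_0\cap[\e,1-\e]^2$ of diameter at least $\e$. By Theorem~\ref{thm:main}, $C$ is either an arc or an $\e$-large loop of $\mathscr L$.

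If $C$ is an arc, then the closed curve $\Gamma'_n$ stays close to $C$ and comes close to both of its ends. So it crosses a chart about the middle of $C$ at least twice. If $C$ is a loop, divide it into three arcs and fix the corresponding sectors. Then $\Gamma'_n$ crosses one of them, and so does the loop matched with $C$. Both cases contradict Lemma~\ref{lem:one}.
\end{proof}

\section{Concluding Remarks and Open Problems}

Theorem~\ref{thm:main} describes the topology of the contours but not their size, and we do not expect the exponent $2/3$ of Corollary~\ref{cor} to be optimal. Pete (2008) studied the contours of a sum of two independent simple walks. He found that their expected length grows with the diameter with exponent $(1+\sqrt{17})/4$. Local additivity suggests the following.

\begin{pbm}
Does every non-trivial contour of the Brownian sheet have Hausdorff dimension $(1+\sqrt{17})/4$?
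\end{pbm}

The invariance principle \eqref{eq:KLM} needs only two moments. We used higher moments to obtain (R1) and (R2) in all squares at once.

\begin{pbm}
Does Theorem~\ref{thm:walk} hold for every $\nu$ with mean zero and variance one?
\end{pbm}

Lemmas~\ref{lem:finite} and~\ref{lem:lc} apply to any continuous function that is thick in all small squares. Our proof of thickness, however, depends on local additivity, which isotropic fields do not have.

\begin{pbm}
Are the contours of L\'evy's two-parameter Brownian motion locally connected?
\end{pbm}

\end{document}
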